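# Hafnians, perfect matchings and parallel sampling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We approximate the hafnian of a symmetric nonnegative matrix within a factor $1\pm\varepsilon$, and sample a random perfect matching, in polylogarithmic time on polynomially many processors. The only assumption is that near-perfect matchings outweigh perfect ones by at most a polynomial factor. Thus the whole range of the Jerrum–Sinclair algorithm lies in RNC. This range contains the strongly expanding graphs on which Barvinok's estimator was known to have subexponential error. We also obtain RNC algorithms for the ferromagnetic Ising partition function and for sampling perfect matchings of planar bipartite graphs. The algorithm recombines matchings along a binary tree of logarithmic depth, and its analysis rests on a dimension-free entropy inequality.

## 1. Introduction

Let $A$ be a symmetric $n\times n$ matrix with nonnegative entries and zero diagonal. A *matching of $A$* is a set $M$ of disjoint pairs whose weight $A(M)=\prod_{ij\in M}A_{ij}$ is positive. Write $Z_k(A)$ for the total weight of the matchings with $k$ edges. For even $n$, the hafnian is
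$$\operatorname{haf}(A)=Z_{n/2}(A).$$
It counts perfect matchings when $A$ is an adjacency matrix, and computing it exactly is #P-hard [Va].

Two families of randomized algorithms approximate the hafnian. The first uses Markov chains and achieves any prescribed relative error in polynomial time. Jerrum and Sinclair [JS89] obtained such an algorithm when $Z_{n/2-1}/Z_{n/2}$ is polynomially bounded. This assumption was removed for bipartite graphs by Jerrum, Sinclair and Vigoda [JSV] (see [CGVY] for a faster algorithm), and recently for all graphs by OpenAI [OA] (see also [LM]). All these chains run for polynomially many consecutive steps.

The second family consists of the determinant estimators of Godsil and Gutman [GG] and Barvinok [Ba]. These run in polylogarithmic parallel time, but they are much less accurate. Barvinok's error is exponential in $n$ in general. Rudelson, Samorodnitsky and Zeitouni [RSZ] showed that it is subexponential for a class of dense, strongly expanding graphs.

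This paper asks whether one algorithm can have both the accuracy of the first family and the speed of the second. The question of generating a random perfect matching in RNC goes back to Mulmuley, Vazirani and Vazirani [MVV]. Teng [Te] showed that the natural simulations of the Markov chain algorithms are P-complete. Sampling in parallel has been open even for planar graphs, where exact counting is in NC [AHSS]; the reduction from sampling to counting in [AGR] takes a power of $n$ rounds. Polylogarithmic parallel samplers are known under conditions of weak dependence [LY], and for the ferromagnetic Ising model in a nonzero field [CLYZ].

We use the following conventions. Inputs are rational numbers with at most $\tau$ bits, and $\varepsilon\in(0,1/2)$. An algorithm is *$N$-fast* if it runs in time $O(\log^2N)$ on a randomized PRAM with $N^{O(1)}$ processors. It *approximates* a number if its relative error is at most $\varepsilon$ with probability at least $3/4$. It *samples* a measure if its output is within total variation distance $\varepsilon$ of that measure. We denote by $\pi_A$ the measure on perfect matchings given by $\pi_A(M)=A(M)/\operatorname{haf}(A)$.

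We begin with the graphs of [RSZ]. For a vertex set $J$, let $\partial J$ be its outer vertex boundary, and let $c(J)$ be the number of connected components of the subgraph induced on $J$.

**Definition 1.1** ([RSZ]). A graph is *$\kappa$-strongly expanding up to level $m$* if $|\partial J|-c(J)\ge\kappa|J|$ whenever $|J|\le m$.

**Theorem 1.2.** *Fix $\alpha,\kappa\in(0,1)$. Let $A$ be the adjacency matrix of a graph with an even number $n\ge n_0(\alpha,\kappa)$ of vertices and minimal degree at least $\alpha n$. Assume that the graph is $\kappa$-strongly expanding up to level $n(1-\alpha)/(1+\kappa/4)$. Then $\operatorname{haf}(A)>0$, and there are $(n/\varepsilon)$-fast algorithms which approximate $\operatorname{haf}(A)$ and sample $\pi_A$. The implied constants depend on $\alpha$ and $\kappa$.*

Neither density nor expansion is essential. For $\operatorname{haf}(A)>0$, put
$$\rho(A)=\max_{i,j}A_{ij}\cdot\frac{Z_{n/2-1}(A)}{Z_{n/2}(A)} .$$
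Our main result is the following.

**Theorem 1.3.** *There are $(nr\tau/\varepsilon)$-fast algorithms which, given $A$ and a number $r\ge\rho(A)$, approximate $\operatorname{haf}(A)$ and sample $\pi_A$.*

A polynomial bound on $\rho$ is the hypothesis of [JS89]. It holds, for example, for graphs of minimal degree at least $n/2$ [JS89], for periodic lattices [KRS], and for regular graphs of bounded degree with sufficiently strong spectral expansion [ENO].

For bipartite graphs, rough estimates of the minors can replace this hypothesis. Let $B$ be a nonnegative square matrix with positive permanent, and let $A$ be the corresponding symmetric bipartite matrix. Put $g_{uv}=\operatorname{per}(B^{uv})/\operatorname{per}(B)$, where $B^{uv}$ is $B$ without row $u$ and column $v$.

**Theorem 1.4.** *There are $(nK\tau/\varepsilon)$-fast algorithms which, given $B$, a number $K\ge1$ and numbers $\hat g_{uv}$ with $\hat g_{uv}/K\le g_{uv}\le\hat g_{uv}$, approximate $\operatorname{per}(B)$ and sample $\pi_A$.*

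**Corollary 1.5.** *The following tasks can be carried out in polylogarithmic time on polynomially many processors, both measured in the input length and $1/\varepsilon$.*

1. *Sampling $\pi_A$ for any weighted planar bipartite graph with a perfect matching.*
2. *Approximating the ferromagnetic Ising partition function*
$$\sum_{\sigma\in\{\pm1\}^V}\ \prod_{uv\in E}(1+t_{uv}\sigma_u\sigma_v)$$
*for any graph $(V,E)$ and any $t_{uv}\in[0,1]$.*

Part (2) is a parallel version of [JS93]. It holds at every temperature and requires no external field.

These statements follow from a result on matchings of all sizes. Put $Z(A)=\sum_kZ_k(A)$, and let $\mu_A(M)=A(M)/Z(A)$ be the monomer–dimer measure.

**Theorem 1.6.** *There are $(n\lambda\tau/\varepsilon)$-fast algorithms which, given $\lambda\ge1$ and a matrix $A$ with entries in $[0,\lambda]$, approximate $Z(A)$ and sample $\mu_A$.*

The sampler is built from one operation. Throughout the paper,
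$$\gamma=2^{-10},\qquad q=\frac{1/2+\gamma}{1/2-\gamma}=\frac{513}{511}.$$

**Definition 1.7.** The *crossover* of two matchings $M,M'$ is the following random matching. Keep all edges of $M\cap M'$. In each component $C$ of $M\triangle M'$, independently, keep one of the two sets $C\cap M$ and $C\cap M'$. If they have the same size, choose by a fair coin. Otherwise choose the larger one with probability $1/2+\gamma$.

Let $D(X\,\|\,\mu)$ denote the relative entropy of the law of $X$ with respect to $\mu$.

**Theorem 1.8.** *Let $(M,M')$ be any random pair of matchings of $A$, and let $M''$ be their crossover. Then*
$$D(M''\,\|\,\mu_A)\le\tfrac23\,D\big((M,M')\,\|\,\mu_A\otimes\mu_{A/q}\big).$$

If $\gamma$ were zero, this would hold with constant $1/2$ for a simple reason: $M''$ has the same law as the complementary matching, and relative entropy with respect to a product measure is superadditive. The point of Theorem 1.8 is that it survives a *constant* ratio $q$, although $\mu_A$ and $\mu_{A/q}$ are typically almost mutually singular. As a result, $O(\log(n\lambda))$ levels suffice to pass from nearly empty matchings to $\mu_A$.

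The operation itself has several precedents. Exchanging clusters between replicas at different temperatures is due to Swendsen and Wang [SW]. Crossover of matchings appears in the work of Rabinovich, Sinclair and Wigderson [RSW], and exchanges of alternating cycles between replicas are central to [OA]. Entropy methods for recombination were developed by Caputo and Sinclair [CS]. Our proof of Theorem 1.8 uses Burkholder's method of special concave functions [Bu], with a correction term of the kind used in [NTV].

**Remark 1.9.** We do not obtain an RNC algorithm for all graphs, since the number of processors in Theorem 1.3 grows polynomially with $\rho(A)$. For bipartite graphs, Theorem 1.4 reduces what remains to estimating permanents within a polynomial factor. The exponent in our processor bound is large, and we have not tried to reduce it.

The paper is organized as follows. Section 2 proves an inequality for decision trees, and Section 3 deduces Theorem 1.8 from it. Section 4 describes the algorithms and proves Theorems 1.6 and 1.3. Section 5 treats scaling and proves Theorem 1.4 and Corollary 1.5. Section 6 shows that strong expansion bounds $\rho$, which gives Theorem 1.2.

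## 2. An inequality for decision trees

Let $I=[\frac12-\gamma,\frac12+\gamma]$. For $a,b>0$ and $h\in I$, write
$$s=\log(a/b),\qquad t=\tanh s,\qquad \eta=h-\tfrac12,$$
and define
$$\chi(s,\eta)=\eta t+\gamma\log\cosh s+32(\gamma^2-\eta^2)t^2,\qquad F(a,b,h)=(ab)^{3/4}\exp\big(\tfrac32\chi(s,\eta)\big).$$

**Lemma 2.1.** *The function $F$ has the following properties.*

1. *$F(a,a,h)=a^{3/2}$ and $F(a,b,h)=F(b,a,1-h)$.*
2. *$F(a,b,h)\ge(a^hb^{1-h})^{3/2}$.*
3. *For fixed $b$, the function $(x,h)\mapsto F(x/h,b,h)$ is concave on $(0,\infty)\times I$.*

*Proof.* Part (1) holds because $\chi(0,\eta)=0$ and $\chi(-s,-\eta)=\chi(s,\eta)$.

For (2), note that $a^hb^{1-h}=\sqrt{ab}\,e^{\eta s}$, so we need $\chi\ge\eta s$. This follows from $|s-\tanh s|\le\log\cosh s$. Both sides of the last inequality are even and vanish at $0$, and for $s>0$ their derivatives are $t^2\le t$.

For (3), move $(x,h)$ along a line, with $h'=v$, and put $a=x/h$ and $u=a'/a$. Then $a''=-2a'v/h$. Hence the second derivative of $F$ along the line is
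$$F_{aa}a'^2+2(F_{ah}-F_a/h)a'v+F_{hh}v^2=F\cdot(Q_{11}u^2+2Q_{12}uv+Q_{22}v^2).$$
With $\sigma=aF_a/F=\frac32(\frac12+\chi_s)$, the coefficients are
$$\begin{aligned}
Q_{11}&=\tfrac32\chi_{ss}-\sigma(1-\sigma),\\
Q_{12}&=\tfrac32\Big[(\chi_{s\eta}-1)-\frac{\chi_s-\eta}{h}+\sigma\chi_\eta\Big],\\
Q_{22}&=\tfrac32\chi_{\eta\eta}+\tfrac94\chi_\eta^2 .
\end{aligned}$$
Since $dt/ds=1-t^2$, we have
$$\begin{aligned}
\chi_s-\eta&=-\eta t^2+\gamma t+64(\gamma^2-\eta^2)t(1-t^2),\\
\chi_{ss}&=(1-t^2)\big[-2\eta t+\gamma+64(\gamma^2-\eta^2)(1-3t^2)\big],\\
\chi_\eta&=t-64\eta t^2,\qquad \chi_{s\eta}=(1-t^2)(1-128\eta t),\qquad \chi_{\eta\eta}=-64t^2 .
\end{aligned}$$
Using $|t|\le1$ and $|\eta|\le\gamma=2^{-10}$, we get
$$|\chi_s-\eta|\le3\gamma|t|,\qquad|\chi_{ss}|\le4\gamma,\qquad|\chi_\eta|\le\tfrac{17}{16}|t|,\qquad|\chi_{s\eta}-1|\le\tfrac98|t| .$$
In particular, $0.744\le\sigma\le0.756$. Therefore
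$$\begin{aligned}
Q_{11}&\le0.006-0.184<-\tfrac16,\\
|Q_{12}|&\le\tfrac32(1.125+0.007+0.804)|t|\le3|t|,\\
Q_{22}&\le-96t^2+3t^2=-93t^2 .
\end{aligned}$$
Thus $Q_{11}Q_{22}\ge15t^2\ge Q_{12}^2$, and the quadratic form is negative semidefinite. $\square$

Let $\mu,\mu'$ be probability measures with full support on a finite set $\Omega$. A *decision tree* on $\Omega\times\Omega$ is a finite rooted tree whose nodes are nonempty rectangles $\mathcal X\times\mathcal Y$. The root is $\Omega\times\Omega$, and the children of an internal node are obtained by partitioning either $\mathcal X$ or $\mathcal Y$.

Given $\psi:\Omega\to(0,\infty)$, attach to a rectangle $R=\mathcal X\times\mathcal Y$ the numbers
$$p(R)=\frac{\mu(\mathcal X)\mu'(\mathcal Y)+\mu'(\mathcal X)\mu(\mathcal Y)}2,\qquad h(R)=\frac{\mu(\mathcal X)\mu'(\mathcal Y)}{2p(R)},$$
$$a(R)=\mathbb E_\mu[\psi\mid\mathcal X],\qquad b(R)=\mathbb E_\mu[\psi\mid\mathcal Y].$$
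Note that both conditional expectations are taken under $\mu$.

**Lemma 2.2.** *If $h(R)\in I$ for every leaf $R$, then*
$$\sum_{R\text{ leaf}}p(R)\big(a(R)^{h(R)}\,b(R)^{1-h(R)}\big)^{3/2}\le(\mathbb E_\mu\psi)^{3/2}.$$

*Proof.* Both $p$ and $ph$ are measures on $\Omega\times\Omega$, so they are additive over the children of a node. Hence $h\in I$ at every node.

Suppose that the children of $R$ partition $\mathcal X$. Then $b$ is the same at $R$ and at all its children. Moreover,
$$pha=\tfrac12\,\mu'(\mathcal Y)\sum_{\omega\in\mathcal X}\mu(\omega)\psi(\omega)$$
is additive over the children. Thus the value of $(ha,h)$ at $R$ is the $p$-weighted average of its values at the children. By Lemma 2.1(3), the sum of $pF(a,b,h)$ over the children is at most its value at $R$.

Suppose instead that the children partition $\mathcal Y$. Then $a$ is constant and $p(1-h)b$ is additive. The same conclusion follows from the symmetry in Lemma 2.1(1).

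Consequently, the sum of $pF$ over the leaves is at most its value at the root. There $p=1$ and $a=b=\mathbb E_\mu\psi$. Parts (1) and (2) of Lemma 2.1 complete the proof. $\square$

## 3. Entropy contraction for the crossover

Let $\Omega$ be the set of matchings of $A$, and put $\mu=\mu_A$ and $\mu'=\mu_{A/q}$. Let $(X,Y)$ have law $\mu\otimes\mu'$, and let $U=X\uplus Y$ be the union with multiplicities.

The probability of $(X,Y)$ is proportional to $A(X)A(Y)q^{-|Y|}$. Both $A(X)A(Y)$ and $|X|+|Y|$ are determined by $U$. So, given $U$, each way of splitting $U$ into an ordered pair of matchings has probability proportional to $q^{|X|}$. The components of $U$ are isolated vertices, doubled edges, paths and even cycles. In each of them the two alternating classes differ in size by at most one. Since $q/(1+q)=1/2+\gamma$, we conclude that
$$\text{the conditional law of $X$ given $U$ is the law of the crossover of any two matchings with union $U$.}\tag{3.1}$$

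For $\psi:\Omega\to(0,\infty)$, define the conditional geometric mean
$$G_\psi(U)=\exp\mathbb E[\log\psi(X)\mid U].$$

**Proposition 3.1.** *For every $A$ and every $\psi>0$,*
$$\mathbb E\,G_\psi(U)^{3/2}\le(\mathbb E_\mu\psi)^{3/2}.$$

*Proof.* We use induction on $n$. The case $n=0$ is trivial.

Explore the component of vertex $1$ in $U$ as follows. Start with $S=\{1\}$. While some vertex of $S$ has not been examined in both matchings, take the first such vertex and the first matching in which it has not been examined. Ask for its partner in that matching, and add the partner, if there is one, to $S$. Each question concerns only $X$ or only $Y$, so this procedure is a decision tree on $\Omega\times\Omega$.

At the end, $S$ is the vertex set of the component. We have learned exactly the pair $\omega=(X_\omega,Y_\omega)$ consisting of the edges of $X$ and of $Y$ that meet $S$. Denote the corresponding leaf by $R_\omega=\mathcal X_\omega\times\mathcal Y_\omega$. The reversed pair $\bar\omega=(Y_\omega,X_\omega)$ also indexes a leaf.

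Let $A'$ be the principal submatrix of $A$ on the complement of $S$. Then
$$\mu(\mathcal X_\omega)=\frac{A(X_\omega)Z(A')}{Z(A)},\qquad \mu'(\mathcal X_\omega)=\frac{q^{-|X_\omega|}A(X_\omega)Z(A'/q)}{Z(A/q)},$$
and the same formulas hold for $\mathcal Y_\omega$. The partition functions cancel in the ratio
$$\frac{\mu(\mathcal X_\omega)\mu'(\mathcal Y_\omega)}{\mu'(\mathcal X_\omega)\mu(\mathcal Y_\omega)}=q^{|X_\omega|-|Y_\omega|}\in[q^{-1},q].$$
Hence $h_\omega:=h(R_\omega)$ belongs to $I$, and Lemma 2.2 applies.

Now condition on the component, that is, on the unordered pair $\{\omega,\bar\omega\}$. The outcome is $\omega$ with probability $h_\omega$ and $\bar\omega$ with probability $1-h_\omega$. If $\omega=\bar\omega$, then $h_\omega=1/2$, and the formulas below remain valid. Independently of this outcome, the restrictions of $X$ and $Y$ to the complement of $S$ have law $\mu_{A'}\otimes\mu_{A'/q}$. Let $U'$ be their union, and put $\psi_\omega(N)=\psi(X_\omega\cup N)$ for a matching $N$ of $A'$. Then
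$$G_\psi(U)=G_{\psi_\omega}(U')^{h_\omega}\,G_{\psi_{\bar\omega}}(U')^{1-h_\omega}.$$
The $\mu_{A'}$-means of $\psi_\omega$ and $\psi_{\bar\omega}$ are $a(R_\omega)$ and $b(R_\omega)$, respectively. By Hölder's inequality and the induction hypothesis for $A'$,
$$\mathbb E\big[G_\psi(U)^{3/2}\mid\{\omega,\bar\omega\}\big]\le\big(a(R_\omega)^{h_\omega}\,b(R_\omega)^{1-h_\omega}\big)^{3/2}.$$

The right-hand side is unchanged when $\omega$ is replaced by $\bar\omega$. Also, $p(R_\omega)$ is the average of the probabilities of $\omega$ and $\bar\omega$. The expectation of the right-hand side is therefore the sum bounded in Lemma 2.2. $\square$

*Proof of Theorem 1.8.* Let $P$ be the law of $U$, let $W=M\uplus M'$, and let $f$ be the density of the law of $M''$ with respect to $\mu$. Fix $\delta>0$ and put $\psi=f+\delta$. By (3.1),
$$D(M''\,\|\,\mu)=\mathbb E\log f(M'')\le\mathbb E\log\psi(M'')=\mathbb E\log G_\psi(W).$$
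The variational inequality for relative entropy and Proposition 3.1 give
$$\tfrac32\,\mathbb E\log G_\psi(W)\le D(W\,\|\,P)+\log\mathbb E\,G_\psi(U)^{3/2}\le D(W\,\|\,P)+\tfrac32\log(1+\delta).$$
Finally, $D(W\,\|\,P)\le D((M,M')\,\|\,\mu\otimes\mu')$, because relative entropy does not increase under maps. Let $\delta\to0$. $\square$

## 4. Sampling and counting

*Proof of Theorem 1.6.* Put $N=n\lambda\tau/\varepsilon$. We first construct the sampler. Let $L$ be the least nonnegative integer with $q^{-L}\lambda n^2\le1$, and put
$$A_j=q^{j-L}A,\qquad 0\le j\le L.$$
Thus $A_L=A$, $A_{j-1}=A_j/q$, and $L=O(\log N)$. Define random matchings $X_{j,k}$ recursively.

- For every $k\ge0$, $X_{0,k}$ is a sample from $\mu_{A_0}$.
- For $j\ge1$, $X_{j,0}$ is the empty matching.
- For $j,k\ge1$, $X_{j,k}$ is the crossover of independent copies of $X_{j,k-1}$ and $X_{j-1,k-1}$.

Let $e_{j,k}=D(X_{j,k}\,\|\,\mu_{A_j})$. Then $e_{0,k}=0$. Since $Z(A_j)\le\prod_{u<v}(1+(A_j)_{uv})$, we also have
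$$e_{j,0}=\log Z(A_j)\le\lambda n^2\qquad(j\ge1).$$
Relative entropy is additive for independent pairs, so Theorem 1.8 gives
$$e_{j,k}\le\tfrac23(e_{j,k-1}+e_{j-1,k-1}).$$
As $\frac23(1+\frac18)=\frac34$, induction on $k$ yields
$$e_{j,k}\le\lambda n^2\,8^j\,(3/4)^k .$$
Hence $e_{L,T}\le\varepsilon^2/2$ for some explicit $T=O(\log N)$. By Pinsker's inequality, the law of $X_{L,T}$ is within $\varepsilon/2$ of $\mu_A$.

The recursion for $X_{L,T}$ is a binary tree of depth at most $T$, with at most $2^T=N^{O(1)}$ leaves. All crossovers at the same depth can be performed simultaneously. Each takes time $O(\log n)$, since the paths and cycles of a graph of maximal degree two can be identified by pointer jumping.

It remains to produce the leaves with $j=0$. Include each pair $uv$ independently with probability $(A_0)_{uv}/(1+(A_0)_{uv})$. Conditioned on being a matching, the resulting set has law $\mu_{A_0}$. It is empty, and hence a matching, with probability at least $1/2$, because $\sum_{u<v}(A_0)_{uv}\le1/2$.

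For each leaf, make $O(\log N)$ such trials in parallel, with the probabilities rounded down to $O(\log N)$ binary digits. Take the first trial that is a matching, or the empty matching if there is none. With suitable constants, the total variation error is at most $\varepsilon2^{-T-1}$ per leaf, and at most $\varepsilon/2$ in total. This gives an $N$-fast sampler.

To approximate $Z(A)$, put $A^{(i)}=(1+1/n)^{i-s}A$ for $0\le i\le s$. Here $s=O(n\log N)$ is chosen so that the entries of $A^{(0)}$ sum to at most $\varepsilon/8$. Then $1\le Z(A^{(0)})\le e^{\varepsilon/8}$, and
$$\frac{Z(A^{(i+1)})}{Z(A^{(i)})}=\mathbb E_{\mu_{A^{(i)}}}(1+1/n)^{|M|}.$$
The random variable on the right lies in $[1,2]$. By Hoeffding's inequality, $N^{O(1)}$ independent samples estimate its mean within $\varepsilon/(8s)$, except with probability $1/(10s)$.

Draw all samples for all $i$ simultaneously, accurately enough that their total variation errors sum to at most $1/10$. The product of the $s$ estimates is then within a factor $1\pm\varepsilon$ of $Z(A)$ with probability at least $4/5$. All the arithmetic consists of sums, products and quotients of $N^{O(1)}$ numbers of $N^{O(1)}$ bits, and takes time $O(\log^2N)$. $\square$

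*Proof of Theorem 1.3.* Divide $A$ by its largest entry. This changes neither $\rho(A)$ nor $\pi_A$, and it multiplies the hafnian by a known factor.

By the Heilmann–Lieb theorem [HL], the polynomial $\sum_kZ_k(A)x^k$ has only real zeros, so the sequence $Z_k(A)$ is log-concave. Therefore
$$Z_{n/2-j}(A)\le r^j\operatorname{haf}(A)\qquad\text{for all }j .$$
Put $\lambda=4r/\varepsilon$. Then
$$1\le\frac{Z(\lambda A)}{\lambda^{n/2}\operatorname{haf}(A)}\le\sum_{j\ge0}(\varepsilon/4)^j\le1+\varepsilon/3 .$$
In particular, a sample from $\mu_{\lambda A}$ is a perfect matching with probability at least $1-\varepsilon/3$. Conditioned on this event, its law is $\pi_A$. Apply Theorem 1.6 to $\lambda A$ with accuracy $\varepsilon/3$. $\square$

## 5. Scaling and proofs of Theorem 1.4 and Corollary 1.5

We show that the rows and columns of $B$ can be rescaled so that $\rho$ becomes small. The first step is a version of a standard switching inequality; compare [JSV].

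**Lemma 5.1.** *For all rows $u,u'$ and columns $v,v'$,*
$$g_{uv}B_{uv}\le1,\qquad g_{uv}\,B_{u'v}\,g_{u'v'}\le g_{uv'} .$$

*Proof.* The number $g_{uv}B_{uv}$ is the $\pi_A$-probability of the edge $uv$. This proves the first inequality, and also the second when $u=u'$ or $v=v'$.

Otherwise, let $M_1$ be a matching missing exactly $u,v$, and let $M_2$ be a matching missing exactly $u',v'$. In the multigraph $W=M_1\uplus M_2\uplus\{u'v\}$, the vertices $u,v'$ have degree one and all others have degree two. Since the graph is bipartite, $W$ consists of a path of odd length from $u$ to $v'$, some doubled edges, and some number $k$ of even cycles of length at least four.

Hence $W$ splits in exactly $2^k$ ways into a perfect matching and a matching missing $u,v'$. On the other hand, $W$ arises from at most $2^k$ pairs $(M_1,M_2)$: after the edge $u'v$ is removed, the splitting of each remaining path is forced by its endpoints. Summing the weights over $W$ proves the lemma. $\square$

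*Proof of Theorem 1.4.* Form a directed graph on the rows and columns, with the following arcs.

- If $\hat g_{uv}>0$, there is an arc $u\to v$ of length $\lceil\log_2(K/\hat g_{uv})\rceil$. This length is at least $-\log_2g_{uv}$.
- If $B_{uv}>0$, there is an arc $v\to u$ of length $\lceil-\log_2B_{uv}\rceil$.

Consider a closed walk $u_1,v_1,\dots,u_k,v_k,u_{k+1}=u_1$. Repeated use of Lemma 5.1 gives
$$\prod_{i=1}^kg_{u_iv_i}B_{u_{i+1}v_i}\le g_{u_1v_k}B_{u_1v_k}\le1 .$$
So no closed walk has negative length. Let $\phi(x)$ be the least length of a walk ending at $x$, the empty walk included. These integers can be computed by $O(\log n)$ min-plus matrix squarings.

Put $B'_{uv}=2^{\phi(u)-\phi(v)}B_{uv}$. This multiplies the weights of all perfect matchings by the same known factor. For each arc $x\to y$, the difference $\phi(y)-\phi(x)$ is at most the length of the arc. Hence $B'_{uv}\le2$, and the ratios of minors of $B'$ satisfy
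$$g'_{uv}=2^{\phi(v)-\phi(u)}g_{uv}\le2K .$$
The symmetric matrix corresponding to $B'$ thus has
$$\rho=\max_{u,v}B'_{uv}\cdot\sum_{u,v}g'_{uv}\le Kn^2,$$
and Theorem 1.3 applies. $\square$

*Proof of Corollary 1.5.* (1) The total weight of the perfect matchings of a planar graph can be computed exactly in NC, by Kasteleyn's formula [Ka] and its parallel implementation [Vz]. Deleting two vertices preserves planarity. So all the numbers $g_{uv}$ can be computed simultaneously, and Theorem 1.4 applies with $K=1$.

(2) We use Fisher's construction [Fi]. Expanding the product shows that the partition function equals $2^{|V|}\sum_St(S)$. Here $S$ runs over the edge sets with all degrees even, and $t(S)=\prod_{e\in S}t_e$.

Replace each vertex of degree $d>3$ by a path on $d$ vertices whose edges have weight $1$, and attach one original edge to each vertex of the path. This does not change $\sum_St(S)$. So we may assume that all degrees are at most three.

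Next, replace each vertex by a triangle with a pendant edge at each corner, with all six edges of weight $1$. Attach the original edges to distinct pendant vertices. If an even number of pendant vertices is removed from this gadget, what remains has exactly one perfect matching. If an odd number is removed, it has none. The resulting $n\times n$ matrix $A$ therefore has $\operatorname{haf}(A)=\sum_St(S)$.

Consider the matchings of $A$ that miss exactly two given vertices, lying in the gadgets of $u$ and $v$. Such a matching is determined by its set $S$ of original edges, since a gadget contains no even cycle. The set of odd-degree vertices of $S$ is $\{u,v\}$ if $u\neq v$, and is empty if $u=v$. The total weight of these matchings is thus at most
$$2^{-|V|}\sum_\sigma\sigma_u\sigma_v\prod_{xy\in E}(1+t_{xy}\sigma_x\sigma_y)\le\operatorname{haf}(A).$$
Hence $\rho(A)\le n^2$, and Theorem 1.3 applies. $\square$

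## 6. Strong expansion and proof of Theorem 1.2

**Proposition 6.1.** *Under the assumptions of Theorem 1.2, every matching which is not perfect has an augmenting path of length at most $k=k(\alpha,\kappa)$.*

The proposition shows that a perfect matching exists. It also gives a map from near-perfect to perfect matchings under which each perfect matching has at most $n^{k+2}$ preimages. Thus $\rho(A)\le n^{k+2}$, and Theorem 1.2 follows from Theorem 1.3.

To prove the proposition, we run Edmonds' blossom algorithm [Ed] in rounds. Fix a matching $M$ with at least two exposed vertices. An *$f$-forest* is a rooted forest whose nodes are disjoint nonempty vertex sets, each labelled outer or inner, with the following properties.

- **(F1)** The roots are outer. Each root contains exactly one exposed vertex, and every exposed vertex lies in a root. The children of an outer node are inner. An inner node is a single vertex and has exactly one child, which is outer.
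- **(F2)** No edge of $M$ has exactly one end in the union of the nodes.
- **(F3)** Each vertex $a$ of an outer node is the end of an alternating path $Q_a$ of even length at most $f$, starting at the exposed vertex of its tree. This path stays in the nodes on the tree path from the root to the node of $a$. It visits them in order, in one segment each, and it leaves every inner node along an edge of $M$.

By (F1), there are at least two more outer nodes than inner ones. A vertex is called outer or inner according to the label of its node. The exposed vertices, taken as singletons, form a $0$-forest.

**Lemma 6.2.** *Let $J$ be the set of outer vertices of an $f$-forest. Either $M$ has an augmenting path of length at most $2f+1$, or there is a $(2f+2)$-forest with the following properties: all vertices of $J$ are outer, all vertices of $\partial J$ belong to the forest, and adjacent vertices of $J$ lie in the same node.*

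*Proof.* If an edge $aa'$ joins outer vertices of different trees, then $Q_a$, $aa'$ and $Q_{a'}$ form the required augmenting path. Assume that there is no such edge.

First we grow the forest. For each edge $xy\in M$ outside the forest with an end adjacent to $J$, choose such an end $x$ and a neighbor $a\in J$. Make $\{x\}$ an inner child of the node of $a$, and make $\{y\}$ its outer child. Let $Q_y$ be $Q_a$ followed by $x,y$. Now $\partial J$ lies in the forest.

Next, for each edge $aa'$ with $a,a'\in J$ in different nodes, mark the tree path between these nodes. Merge each connected union of marked paths into one outer node. The top node of a marked path is outer, and an inner node on a marked path has its child on that path. So (F1) and (F2) persist, and the existing paths $Q_a$ still satisfy (F3).

It remains to define $Q_x$ for an inner vertex $x$ on the marked path of an edge $aa'$. We may assume that $x$ is an ancestor of the node of $a$ and not of the node of $a'$. The edge $aa'$ is not in $M$, since the last edge of $Q_a$ is in $M$ and comes from the node of $a$ or from an inner vertex.

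Let $Q_x$ follow $Q_{a'}$, then the edge $a'a$, and then $Q_a$ backwards until it reaches $x$. By (F3), the first and last pieces lie in different nodes, and the last piece arrives at $x$ along an edge of $M$. So $Q_x$ is an alternating path of even length at most $2f+1$. From $a'$ onwards it stays in the merged node, and hence it satisfies (F3). $\square$

*Proof of Proposition 6.1.* Suppose first that $\alpha\ge1/2$, and let $u,v$ be exposed. If there is no augmenting path of length $1$ or $3$, then $u$ and $v$ have no exposed neighbors and send at most two edges in total to each edge of $M$. Their degrees then sum to at most $2|M|<n$, which is impossible.

Assume from now on that $\alpha<1/2$. Put
$$\delta=\frac{\alpha\kappa}{100},\qquad m=\Big\lfloor\frac{n(1-\alpha)}{1+\kappa/4}\Big\rfloor .$$
We claim that, for large $n$ and every vertex set $J$,
$$|J|\ge\alpha n/2\ \text{ and }\ |\partial J|\le c(J)+3\delta n\quad\Longrightarrow\quad|J|\ge(1-\alpha+\kappa/4)n.\tag{6.1}$$

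Indeed, $|J|\le m$ would give $\kappa\alpha n/2\le3\delta n$, so $|J|>m$. There is no independent set of size $m$, because such a set together with its boundary would have at least $(2+\kappa)m>n$ vertices. Hence $c(J)<m$, and we can choose $J'\subset J$ of size $m$ meeting every component of $J$. Then $c(J')\ge c(J)$ and $\partial J'\subset\partial J\cup(J\setminus J')$. Strong expansion gives
$$\kappa m\le|\partial J'|-c(J')\le|J|-m+3\delta n .$$
Since $(1+\kappa)m\ge(1-\alpha+0.3\kappa)n-2$, the claim follows.

Now start from the $0$-forest and apply Lemma 6.2 $\lceil1/\delta\rceil+1$ times. If some application produces an augmenting path, its length is bounded in terms of $\delta$, and we are done. Suppose that none does. Let $J_0\subset J_1\subset\cdots$ be the successive sets of outer vertices.

Every edge of $M$ that contains a neighbor of a fixed exposed vertex also contains a vertex of $J_1$. Thus $|J_1|\ge\alpha n/2$. Choose $1\le i\le\lceil1/\delta\rceil$ with $|J_{i+1}\setminus J_i|\le\delta n$. Put $J=J_i$, and let $\ell$ be the number of inner vertices in forest $i+1$. By Lemma 6.2,
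$$|\partial J|\le\ell+\delta n .$$
Each component of $J$ lies in one outer node of forest $i+1$, and at most $\delta n$ outer nodes of that forest miss $J$. Hence
$$c(J)\ge\ell+2-\delta n .$$
Also $c(J)\ge2$, because the exposed vertices lie in different nodes.

It follows that $|\partial J|\le c(J)+2\delta n$, so (6.1) applies to $J$. At most $(\alpha-\kappa/4)n$ vertices lie outside $J$, and therefore every vertex of $J$ has at least $\kappa n/4$ neighbors in $J$. This gives $c(J)\le4/\kappa$, and then $|\partial J|\le3\delta n$ for large $n$.

Every component of $J$ now has a boundary of size at most $3\delta n$, and so it has at least $\alpha n-3\delta n\ge\alpha n/2$ vertices. By (6.1), every component has more than $n/2$ vertices. This contradicts $c(J)\ge2$. $\square$
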